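# Multilevel analysis of kernel herding: convergence beyond the Monte Carlo rate, integration and discrepancy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kernel herding builds an equal-weight quadrature rule by placing each new node at a minimum of the potential of the current error. It outperforms Monte Carlo sampling in experiments, but in infinite-dimensional reproducing kernel Hilbert spaces its general guarantee has remained the Monte Carlo rate $n^{-1/2}$. We prove an algebraically faster rate for positive elliptic pseudodifferential kernels on closed manifolds, with any smooth positive target density and any initial nodes. Matérn kernels of every smoothness and the energy distance are included. For Matérn smoothness $\nu\le1$ in dimension $d$, the rate is $n^{-1/2-\nu/(2d)+\varepsilon}$. For $\nu<1$, the herding nodes integrate Hölder functions of any order $t\neq d$ at the optimal rate, on average over $n$. Finally, Kritzinger's greedy sequence has star discrepancy $O(n^{-1}\log^4n)$. The proofs use multilevel representations of the covariance and precision operators to show that a greedy step dissipates error on every level at once.

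**Keywords:** kernel herding, maximum mean discrepancy, Matérn covariance, greedy sequences, wavelets.

## 1. Introduction

### 1.1. Background and problem formulation

Let $\sigma$ be a probability measure and $K$ a positive definite kernel. For nodes $x_1,x_2,\dots$ set

$$
\eta_n:=\sum_{i=1}^n\delta_{x_i}-n\sigma,\qquad e_n:=\frac1n\Big(\iint K\,d\eta_n\,d\eta_n\Big)^{1/2}. \tag{1.1}
$$

The *maximum mean discrepancy* $e_n$ is the worst-case error of the equal-weight rule on the unit ball of the reproducing kernel Hilbert space (RKHS) of $K$. It is also the root mean square error of that rule for a Gaussian random field with covariance $K$. *Kernel herding*, introduced by Chen, Welling and Smola [6], chooses the nodes greedily. In its simplest form,

$$
x_{n+1}\in\operatorname*{argmin}_x\int K(x,y)\,d\eta_n(y). \tag{1.2}
$$

Since a minimum does not exceed a mean, $n^2e_n^2$ grows by at most a constant in each step. This gives $e_n=O(n^{-1/2})$, the rate of independent sampling.

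In [6] the rate $O(n^{-1})$ was derived under an interior point condition. Bach, Lacoste-Julien and Obozinski [1] showed that, for continuous kernels on compact spaces, this condition fails whenever the RKHS is infinite-dimensional. Their experiments with periodic Sobolev kernels nevertheless showed fast convergence. This left the following problem: *does kernel herding converge faster than Monte Carlo in infinite-dimensional spaces such as Sobolev spaces?* Later general analyses remain at the Monte Carlo order [16]. Faster rates are known for other algorithms, such as kernel thinning [10] and greedy rules with optimized weights [17].

The same question arises in discrepancy theory. Brown and Steinerberger [5] studied (1.2) on the circle and observed much more regularity than could be proved. Kritzinger [12] minimized the $L^2$ discrepancy on $[0,1]$ greedily and obtained the order $n^{-1/2}$. Numerically, his sequence competes with the best low-discrepancy constructions [7]. Steinerberger [20] passed the square-root barrier for an integrated form of its discrepancy, along a subsequence. For greedy maximization of the sum of distances on the sphere, Bilyk, Mastrianni, Matzke and Steinerberger [3] bounded the $L^2$ cap discrepancy by $O(n^{-1/2})$ and found far smaller values numerically. Singular kernels are better understood [2, 3], but they do not define an RKHS.

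The fast rates known to us for (1.2) in infinite dimensions concern the uniform measure on the circle with special initial data, such as a single point. In that case the nodes form an explicit sequence of van der Corput type [15, 23].

### 1.2. Contributions

We answer the question affirmatively for elliptic kernels of any finite smoothness $\nu>0$ on closed manifolds of any dimension $d$. For every $n$ and every $\varepsilon>0$ we prove

$$
e_n\le C_\varepsilon\, n^{-1/2-\delta+\varepsilon},\qquad 
\delta:=\begin{cases}\dfrac{\nu}{2d},&\nu\le1,\\[2mm] \dfrac{1}{2(d+\nu-1)},&\nu\ge1,\end{cases} \tag{1.3}
$$

see Theorem 4.1. The kernel need not be stationary, and the target need not be uniform.

For $\nu<1$ we also determine the worst-case error on the Hölder class $C^t$, averaged over $N<n\le2N$. It has the optimal order $N^{-\min\{t/d,1\}}$ for every $t\ne d$ (Theorem 4.4). In this averaged sense, the rate $1/n$ proposed in [6] holds for smooth integrands.

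In one dimension we prove that Kritzinger's sequence has star discrepancy $O(n^{-1}\log^4n)$, after any initial segment (Theorem 4.5). This is optimal up to the power of the logarithm.

Our starting point is the approach of Harbrecht, Herrmann, Kirchner and Schwab [11] to Gaussian random fields, which builds on wavelet compression [8]. They show that in wavelet coordinates a pseudodifferential covariance is spectrally equivalent to a diagonal matrix, and that its inverse, the precision operator, is also numerically sparse. They apply this to simulation, covariance estimation and kriging.

We apply these two facts to the nonlinear iteration (1.2). The first splits $e_n^2$ into levels. The second bounds the wavelet coefficients of $\eta_n$ near a new node by local averages of the potential above its minimum. We then construct one Lyapunov function for each level, which the greedy step decreases by a multiple of these averages, up to a small source term. Wavelet coefficients have been used before to design online point selection rules [9]. Here they serve only to analyze the unmodified algorithm.

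### 1.3. Outline

Section 2 fixes the class of kernels and algorithms. Section 3 proves the levelwise dissipation inequality, and Section 4 derives the three convergence results. Section 5 states what remains open. Appendices A and B contain the pseudodifferential estimates and the wavelet construction. Appendix C proves the one-dimensional theorem.

### 1.4. Notation

We write $\eta(f)=\int f\,d\eta$ and identify a function $f$ with the measure $f\sigma$. The pairing $\langle\cdot,\cdot\rangle$ extends the inner product of $L^2(\sigma)$, and $\|\cdot\|_t$ is the norm of the Sobolev space $H^t$. The Hörmander class of operators of order $r$ is denoted by $OPS^r=OPS^r_{1,0}$. For integer $t$, the Hölder space $C^t$ means $C^{t-1,1}$.

Constants in $\lesssim$ and $\simeq$ may depend on the fixed data of the problem. They never depend on levels, wavelet indices or the number of nodes. Dependence on the auxiliary integer $\ell$ is always displayed.

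## 2. Kernel herding on manifolds

**Assumption 2.1.**

(I) $\mathcal M$ is a smooth, closed, connected manifold of dimension $d\ge1$, and $\sigma$ is a probability measure on $\mathcal M$ with a smooth positive density.

(II) The kernel $K$ is real, continuous and symmetric. The operator $\mathcal Kf=\int K(\cdot,y)f(y)\,d\sigma(y)$ is a classical elliptic pseudodifferential operator of order $-(d+2\nu)$, where $\nu>0$. Moreover, $\langle\mathcal Kf,f\rangle>0$ for all smooth $f\neq0$ with $\sigma(f)=0$.

We abbreviate

$$
b:=2\nu,\qquad m:=d+b.
$$

**Example 2.2.** The following kernels satisfy (II), for every $\sigma$ as in (I).

(a) The Whittle–Matérn kernel of $(\kappa^2-\Delta)^{-\nu-d/2}$, for any Riemannian metric and $\kappa>0$.

(b) The restriction to a closed submanifold of Euclidean space of a Matérn kernel, such as $e^{-|x-y|}$, or of $-|x-y|^{2\nu}$ with $0<\nu<1$.

(c) The periodic Sobolev kernels $\sum_{k\ne0}|k|^{-m}e^{2\pi ik\cdot(x-y)}$ on the torus.

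**Definition 2.3.** A sequence $(x_n)$ in $\mathcal M$ is a *herding sequence* if there are $n_0\ge0$ and $w\in C^\infty(\mathcal M)$ such that

$$
x_{n+1}\in\operatorname*{argmin}_{\mathcal M}\,(\mathcal K\eta_n+w)\qquad\text{for all }n\ge n_0 .
$$

The first $n_0$ nodes and the resolution of ties are arbitrary. The choice $w=0$ gives (1.2), and $w=-\mathcal K1$ gives the rule of [6]. The smooth function $w(x)=\frac12K(x,x)-\mathcal K1(x)$ gives greedy minimization of $e_{n+1}$.

We fix a Riemannian metric of diameter less than one whose normalized volume is $\sigma$. Such a metric is obtained from any other by a conformal change. From now on, $\Delta$ and the balls $B(x,r)$ refer to this metric. With $\Pi f:=\sigma(f)$, define the centered covariance operator

$$
\mathcal C:=(I-\Pi)\mathcal K(I-\Pi)+\Pi .
$$

**Proposition 2.4.** *The precision operator $\mathcal P:=\mathcal C^{-1}$ exists and belongs to $OPS^m$. Its square root $\mathcal A$ satisfies $\mathcal A^{\pm1}\in OPS^{\pm m/2}$ and $\mathcal A1=1$. The potential $u_n:=\mathcal C\eta_n$ is continuous, has mean zero, and differs from $\mathcal K\eta_n$ by a constant. Furthermore, $n^2e_n^2=\|\mathcal A^{-1}\eta_n\|_0^2$.*

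*Proof.* The difference $\mathcal C-\mathcal K$ is smoothing, so $\mathcal C$ is classical and elliptic. It is self-adjoint and strictly positive on smooth functions. Hence it is invertible, and its inverse is classical, elliptic and positive of order $m$. By Seeley's theorem [19], the real power $\mathcal P^z$ of such an operator belongs to $OPS^{mz}$. The remaining claims follow from $\mathcal C1=1$, $\eta_n(1)=0$ and $\eta_n\in H^{-m/2}$, where we use $m/2>d/2$. ∎

## 3. Covariance preconditioning, precision sparsity and dissipation

Throughout this section, Assumption 2.1 holds and $(x_n)$ is a herding sequence.

### 3.1. Multiresolution analysis on manifolds

Fix an integer $R>m+d$. We use functions $\psi_\lambda$, indexed by finite sets $\nabla_j$ for the levels $j\ge0$, with the following properties. They are constructed in Appendix B.

* **(W1)** For $\lambda\in\nabla_j$, the function $\psi_\lambda$ is supported in a ball $B_\lambda$ of radius $2^{-j}$, and its derivatives of order $p\le R$ are $O(2^{jp})$. The balls of each level have uniformly bounded overlap.
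* **(W2)** $\sigma(\psi_\lambda)=0$ on all levels $j\ge1$.
* **(W3)** For $0\le t\le m/2$, the map $\eta\mapsto(\eta(\psi_\lambda))_\lambda$ is bounded from $H^{-t}$ to the sequence space with squared norm $\sum_j2^{j(d-2t)}\sum_{\lambda\in\nabla_j}c_\lambda^2$. It has a bounded left inverse which does not depend on $t$.
* **(W4)** For $0<t\le d+1$, every $f\in C^t$ has a uniformly convergent expansion $f=\sum f_\lambda\psi_\lambda$, with $|f_\lambda|\lesssim2^{-jt}\|f\|_{C^t}$ for $\lambda\in\nabla_j$.

To count nodes, we also fix smooth functions $0\le g_\lambda\le1$ supported in $B_\lambda$. They obey the derivative bounds of (W1) and satisfy $\sigma(g_\lambda)\gtrsim2^{-jd}$.

Write $c_\lambda(n):=\eta_n(\psi_\lambda)$. On level zero we have $B_\lambda=\mathcal M$. Together with (W2), this gives on every level

$$
|c_\lambda(n+1)-c_\lambda(n)|\le L\,\mathbf 1_{B_\lambda}(x_{n+1}) \tag{3.1}
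$$

with a constant $L\ge1$. Thus a coefficient changes only when a node visits its ball.

### 3.2. Covariance operator preconditioning

Fix a parameter $\gamma$ with

$$
0<\gamma<\min\{2,m\},\qquad\gamma\ne b,
$$

and put $\theta_k:=2^{-k\min\{\gamma,b\}}$. Let $\mathcal S_i:=\exp(4^{-i}\Delta)$. For $k\ge0$ define the quadratic form

$$
Q_k(\eta):=2^{-\gamma k}\Big\langle\Big(aI+\sum_{i=0}^k2^{\gamma i}(I-\mathcal S_i)\Big)\mathcal A^{-1}\eta,\ \mathcal A^{-1}\eta\Big\rangle . \tag{3.2}
$$

The constant $a\ge1$ is chosen in the proof of Proposition 3.4 and depends only on $\mathcal M,\sigma,K,\gamma$. The next result shows that $Q_k$ measures the error on the levels $j\ge k$ fully and discounts the coarser levels.

**Proposition 3.1.** *For $\eta\in H^{-m/2}$, $k\ge0$ and $x\in\mathcal M$,*

$$
Q_k(\eta)\simeq\sum_{j\ge0}\min\{1,2^{\gamma(j-k)}\}\,2^{-bj}\sum_{\lambda\in\nabla_j}\eta(\psi_\lambda)^2, \tag{3.3}
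$$

$$
\sum_{\lambda\in\nabla_k}\big(\eta(\psi_\lambda)^2+\eta(g_\lambda)^2\big)\lesssim2^{bk}Q_k(\eta)\lesssim 2^{bk}Q_0(\eta), \tag{3.4}
$$

$$
Q_k(\delta_x-\sigma)\lesssim\theta_k,\qquad Q_0(\eta_n)\simeq n^2e_n^2 . \tag{3.5}
$$

*Proof.* Since $0<\gamma<2$, for all $\tau\ge0$ we have

$$
2^{-\gamma k}\Big(a+\sum_{i=0}^k2^{\gamma i}\big(1-e^{-4^{-i}\tau}\big)\Big)\simeq\min\{1,\,2^{-\gamma k}(1+\tau)^{\gamma/2}\}.
$$

Apply the spectral theorem for $-\Delta$, and use that $\mathcal A\colon H^t\to H^{t-m/2}$ is an isomorphism. This gives

$$
Q_k(\eta)\simeq\inf_{\eta=\eta'+\eta''}\Big(\|\eta'\|_{-m/2}^2+2^{-\gamma k}\|\eta''\|^2_{(\gamma-m)/2}\Big). \tag{3.6}
$$

By (W3), the infimum is equivalent to the corresponding one for sequences with weights $2^{-bj}$ and $2^{\gamma(j-k)-bj}$. Minimizing coordinatewise yields (3.3).

Bounded overlap gives

$$
\Big\|\sum_{\lambda\in\nabla_k}\alpha_\lambda g_\lambda\Big\|_t^2\lesssim2^{k(2t-d)}\sum_{\lambda\in\nabla_k}\alpha_\lambda^2
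$$

for integers $0\le t\le R$, and interpolation extends this to real $t$. We use its dual form with $t=m/2$ for $\eta'$ and with $t=(m-\gamma)/2$ for $\eta''$. By (3.6), this proves the bound for the $g_\lambda$ in (3.4). The other bounds in (3.4) follow from (3.3).

The squared coefficients of $\delta_x-\sigma$ sum to $O(1)$ on each level. Hence (3.3) gives the first part of (3.5). The second part follows from (3.2) and Proposition 2.4. ∎

### 3.3. Precision operator sparsity

The first estimate below is the off-diagonal decay that underlies the compression of $\mathcal P$ in [11]. The second measures the failure of $\mathcal A$ to commute with the heat semigroup. Both are proved in Appendix A.

**Lemma 3.2.** *(i) For $\lambda\in\nabla_j$, $\varphi\in\{\psi_\lambda,g_\lambda\}$, $x\in B_\lambda$ and $y\in\mathcal M$,*

$$
|\mathcal P\varphi(y)-\sigma(\varphi)|\lesssim2^{-jd}\big(2^{-j}+\operatorname{dist}(x,y)\big)^{-d-m}.
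$$

*(ii) Let $\mathcal T_i:=\mathcal A^{-1}(I-\mathcal S_i)\mathcal A$ and $\mathcal R_i:=\mathcal T_i-(I-\mathcal S_i)$. Then $\|\mathcal T_iw\|_{L^\infty}\lesssim4^{-i}$, and the kernel of $\mathcal R_i$ satisfies*

$$
|R_i(x,y)|\lesssim4^{-i}\big(2^{-i}+\operatorname{dist}(x,y)\big)^{-d-1}.
$$

For $n\ge n_0$, the herding rule says precisely that

$$
v_n:=u_n+w-(u_n+w)(x_{n+1})\ge0 .
$$

We introduce the local averages

$$
V_l(n):=2^{ld}\int_{B(x_{n+1},2^{-l})}v_n\,d\sigma,\qquad l\ge0 .
$$

Positivity of $v_n$ gives

$$
V_l(n)\le2^{(l-k)d}V_k(n)\qquad\text{for }l\ge k. \tag{3.7}
$$

For fixed $p>0$, a decomposition into dyadic annuli gives

$$
\int\frac{v_n(y)\,d\sigma(y)}{(2^{-j}+\operatorname{dist}(x_{n+1},y))^{d+p}}\lesssim\sum_{l=0}^j2^{lp}V_l(n). \tag{3.8}
$$

The size of the error on level $j$ near the new node is measured by

$$
\Gamma_j(n):=1+\sum_{\lambda\in\nabla_j:\ x_{n+1}\in B_\lambda}\big(|c_\lambda(n)|+|\eta_n(g_\lambda)|\big).
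$$

**Proposition 3.3.** *For $n\ge n_0$ and $j\ge0$,*

$$
\Gamma_j(n)\lesssim1+2^{bj}\sum_{l=0}^j2^{-m(j-l)}V_l(n).
$$

*Proof.* Let $\varphi$ be one of the boundedly many functions occurring in $\Gamma_j(n)$. Both $u_n$ and $\mathcal P\varphi-\sigma(\varphi)$ have mean zero. Therefore

$$
\eta_n(\varphi)=\langle u_n,\mathcal P\varphi-\sigma(\varphi)\rangle=\langle v_n,\mathcal P\varphi-\sigma(\varphi)\rangle-\langle\mathcal Pw-\sigma(w),\varphi\rangle .
$$

The last term is $O(1)$. For the first term use Lemma 3.2(i) and (3.8) with $p=m=d+b$. ∎

### 3.4. Levelwise dissipation

The herding rule is designed to control only the total error. The following inequality shows that it controls all the forms $Q_k$ simultaneously.

**Proposition 3.4.** *The constant $a$ can be chosen so that the following holds. For every integer $\ell\ge0$ there is $c_\ell>0$ such that, for all $k,n\ge0$,*

$$
Q_k(\eta_{n+1})-Q_k(\eta_n)\le C\theta_k-c_\ell\sum_{j=0}^{k+\ell}2^{\gamma(j-k)-bj}\,\Gamma_j(n). \tag{3.9}
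$$

*In particular, $Q_k(\eta_n)\lesssim n\theta_k$.*

*Proof.* Note first that

$$
\sum_{j\le k+\ell}2^{\gamma(j-k)-bj}\le C_\ell\theta_k. \tag{3.10}
$$

For $n<n_0$ we have $\Gamma_j(n)\lesssim1$, and (3.5) gives $Q_k(\eta_{n+1})\lesssim\theta_k$. So (3.9) holds in this case if $c_\ell$ is small.

Let $n\ge n_0$, and write $x=x_{n+1}$ and $V_l=V_l(n)$. We expand $Q_k(\eta_n+\delta_x-\sigma)$. The mixed term of $\eta_n$ and $\sigma$ vanishes, because $\mathcal A1=\mathcal S_i1=1$ and $\eta_n(1)=0$. Since $\mathcal A^{-1}\eta_n=\mathcal Au_n$, we obtain

$$
Q_k(\eta_{n+1})-Q_k(\eta_n)=Q_k(\delta_x-\sigma)+2^{1-\gamma k}\Big(a\,u_n(x)+\sum_{i=0}^k2^{\gamma i}\,\mathcal T_iu_n(x)\Big). \tag{3.11}
$$

As $u_n$ has mean zero, $u_n(x)=-V_0+O(1)$. As $\mathcal T_i1=0$ and $v_n(x)=0$,

$$
\mathcal T_iu_n(x)=-\mathcal S_iv_n(x)+\mathcal R_iv_n(x)-\mathcal T_iw(x).
$$

The kernel of $\mathcal S_i$ is positive, and it is at least $\alpha2^{id}$ at distances below $2^{-i}$, for some $\alpha>0$ [13]. Hence Lemma 3.2(ii) and (3.8) with $p=1$ give

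$$
\mathcal T_iu_n(x)\le-\alpha V_i+C4^{-i}\sum_{l\le i}2^lV_l+C4^{-i}.
$$

Multiply by $2^{\gamma i}$ and sum over $i\le k$, using $\gamma<2$. The bracket in (3.11) is then at most

$$
Ca-aV_0-\sum_{l=0}^k\big(\alpha-C'2^{-l}\big)2^{\gamma l}V_l ,
$$

where $C'$ does not depend on $a$. Only finitely many $l$ satisfy $C'2^{-l}>\alpha/2$. By (3.7), the terms $C'2^{(\gamma-1)l}V_l$ for these $l$ are absorbed by $aV_0$ once $a$ is large. Together with (3.5), this proves

$$
Q_k(\eta_{n+1})-Q_k(\eta_n)\le C\theta_k-\alpha\sum_{l=0}^k2^{\gamma(l-k)}V_l .
$$

On the other hand, Proposition 3.3 and $\gamma<m$, followed by (3.7) and (3.10), give

$$
\sum_{j\le k+\ell}2^{\gamma(j-k)-bj}\Gamma_j(n)\le C_\ell\theta_k+C\sum_{l\le k+\ell}2^{\gamma(l-k)}V_l\le C'_\ell\Big(\theta_k+\sum_{l\le k}2^{\gamma(l-k)}V_l\Big).
$$

The last two displays imply (3.9). Summing (3.9) from $\eta_0=0$ gives the final claim. ∎

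## 4. Applications: kernel discrepancy, integration, and uniform distribution

### 4.1. Convergence beyond the Monte Carlo rate

**Theorem 4.1.** *Let Assumption 2.1 hold, and let $\delta>0$ be as in (1.3). For every herding sequence and every $\varepsilon>0$ there is a constant $C$ such that*

$$
e_N\le C\,N^{-1/2-\delta+\varepsilon}\qquad\text{for all }N\ge1 .
$$

*The constant depends only on $\mathcal M,\sigma,K,w,n_0$ and $\varepsilon$.*

The proof examines a time at which $Q_k$ is maximal. Little can have been dissipated shortly before such a time. The next lemma turns this into a bound on the coefficients.

**Lemma 4.2.** *Let $n'\le n$, and let $\mathcal V$ be the set of integers $i\in[n',n)$ with $x_{i+1}\in B_\lambda$. If $n'=0$ or $\#\mathcal V\ge|c_\lambda(n)|$, then*

$$
c_\lambda(n)^2\lesssim\sum_{i\in\mathcal V}\big(1+|c_\lambda(i)|\big).
$$

*Proof.* If $n'=0$, sum the increments of $c_\lambda^2$ and use (3.1). Otherwise put $z=|c_\lambda(n)|$. By (3.1), each of the last $\lceil z/(2L)\rceil$ elements $i$ of $\mathcal V$ satisfies $|c_\lambda(i)|+L\ge z/2$. Summing over them gives the claim. ∎

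*Proof of Theorem 4.1.* Fix $0<\gamma<\min\{b,2\}$, so that $\theta_k=2^{-\gamma k}$ and $d+b/2-\gamma>0$. Fix also an integer $\ell\ge1$. Set

$$
M_k:=\max_{0\le n\le N}Q_k(\eta_n),\qquad M:=1+M_0 .
$$

By (3.4),

$$
|c_\lambda(i)|+|\eta_i(g_\lambda)|\lesssim2^{bj/2}\sqrt M\qquad\text{for }\lambda\in\nabla_j,\ i\le N. \tag{4.1}
$$

Given $k$, choose $n\le N$ with $Q_k(\eta_n)=M_k$. Put

$$
T:=\big\lceil C_1\,2^{(k+\ell)(d+b/2)}\sqrt M\,\big\rceil,\qquad n':=\max\{0,n-T\}.
$$

We sum (3.9) over $[n',n)$. Since $Q_k(\eta_n)\ge Q_k(\eta_{n'})$, this yields

$$
\sum_{j\le k+\ell}2^{\gamma(j-k)-bj}\sum_{i=n'}^{n-1}\Gamma_j(i)\le C_\ell\,T2^{-\gamma k}. \tag{4.2}
$$

Let $\lambda\in\nabla_j$ with $j\le k+\ell$. If $n'>0$, the number of visits to $B_\lambda$ in this time window is at least

$$
\sum_{i=n'}^{n-1}g_\lambda(x_{i+1})=T\sigma(g_\lambda)+\eta_n(g_\lambda)-\eta_{n'}(g_\lambda).
$$

By (4.1) and $\sigma(g_\lambda)\gtrsim2^{-jd}$, this exceeds $|c_\lambda(n)|$ if $C_1$ is large. So Lemma 4.2 applies whether or not $n'=0$. With bounded overlap and (4.2), it gives

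$$
\sum_{j\le k+\ell}2^{\gamma(j-k)-bj}\sum_{\lambda\in\nabla_j}c_\lambda(n)^2\le C_\ell\,2^{k(d+b/2-\gamma)}\sqrt M .
$$

In (3.3), the levels $j>k+\ell$ carry the same weights for $Q_k$ as for $Q_{k+\ell}$. Consequently,

$$
M_k\le C_2M_{k+\ell}+C_\ell\,2^{k(d+b/2-\gamma)}\sqrt M, \tag{4.3}
$$

where $C_2\ge1$ does not depend on $\ell$.

Iterate (4.3) from $k=0$ up to $J=q\ell$, and use $M_J\lesssim N2^{-\gamma J}$ from Proposition 3.4. The result is

$$
M\le C_\ell\,C_2^q\Big(N2^{-\gamma J}+2^{J(d+b/2-\gamma)}\sqrt M\Big).
$$

Solving for $M$ gives

$$
M\le C_\ell\,C_2^{2q}\big(N2^{-\gamma J}+2^{J(2d+b-2\gamma)}\big).
$$

Let $q\ge0$ be the largest integer with $2^{q\ell(2d+b-\gamma)}\le N$. Then $C_2^{2q}\le N^{C/\ell}$, and (3.5) gives

$$
N^2e_N^2\lesssim M\le C_\ell\,N^{1-\gamma/(2d+b-\gamma)+C/\ell}.
$$

As $\gamma\uparrow\min\{b,2\}$, the quotient $\gamma/(2d+b-\gamma)$ tends to $2\delta$. We first choose $\gamma$ close to this limit, and then choose $\ell$ large. ∎

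**Remark 4.3.** No $N$-point rule has an error of smaller order than $N^{-1/2-\nu/d}$ [4]. For $\nu\le1$, Theorem 4.1 therefore gives half of the best $N$-point improvement in the exponent, up to $\varepsilon$.

For $d=\nu=1$ the theorem gives $N^{-1+\varepsilon}$. This is optimal for sequences up to $\varepsilon$, since $\|\eta_{n+1}-\eta_n\|_{-m/2}\gtrsim1$.

For $K=-|x-y|$ and the uniform measure on $\mathbb S^2$, the error $e_N$ is a multiple of the $L^2$ cap discrepancy [21]. The bound $N^{-1/2}$ of [3] thus improves to $N^{-5/8+\varepsilon}$.

### 4.2. Optimal integration of Hölder functions

Define

$$
e_{n,t}:=\sup_{\|f\|_{C^t}\le1}\Big|\frac1n\sum_{i=1}^nf(x_i)-\int f\,d\sigma\Big| .
$$

For $t=1$ this is equivalent to the Wasserstein distance $W_1$ between the empirical measure and $\sigma$.

**Theorem 4.4.** *Let Assumption 2.1 hold with $\nu<1$. For every herding sequence, every $t>0$ with $t\neq d$, and all $N\ge2$,*

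$$
\frac1N\sum_{n=N+1}^{2N}e_{n,t}\simeq N^{-\min\{t/d,\,1\}} .
$$

*For $t=d$, the average is $O(N^{-1}\log N)$.*

*Proof.* This time choose $b<\gamma<\min\{2,m\}$, so that $\theta_k=2^{-bk}$. Sum (3.9) with $\ell=0$ over $n<N$, keep the term $j=k$, and use (3.4). Uniformly in $k$, we get

$$
\sum_{n<N}\Gamma_k(n)\lesssim N,\qquad\sum_{\lambda\in\nabla_k}\big(c_\lambda(N)^2+\eta_N(g_\lambda)^2\big)\lesssim N. \tag{4.4}
$$

The first bound controls a coefficient only at the times when its ball is visited. To pass to all times, fix $\lambda\in\nabla_k$ and put $p_n=|c_\lambda(n)|$ and $y_n=\eta_n(g_\lambda)$. Since $y_{n+1}-y_n=g_\lambda(x_{n+1})-\sigma(g_\lambda)$, summation by parts gives

$$
\sigma(g_\lambda)\sum_{n<N}p_n=\sum_{n<N}\Big(p_n\,g_\lambda(x_{n+1})+(p_{n+1}-p_n)\,y_{n+1}\Big)-p_Ny_N .
$$

By (3.1), the summand on the right vanishes unless $x_{n+1}\in B_\lambda$, and then it is $O(\Gamma_k(n))$. Now sum over $\lambda\in\nabla_k$. Bounded overlap, the Cauchy–Schwarz inequality and (4.4) give

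$$
\frac1N\sum_{n<N}\sum_{\lambda\in\nabla_k}|c_\lambda(n)|\lesssim2^{kd}. \tag{4.5}
$$

We also have $\sum_{\lambda\in\nabla_k}|c_\lambda(n)|\lesssim n$, by (3.1). For the upper bounds we may assume $t\le d+1$. Then (W4) and (4.5), with $2N+1$ in place of $N$, imply

$$
\frac1N\sum_{n=N+1}^{2N}n\,e_{n,t}\lesssim\sum_{k\ge0}2^{-kt}\min\{2^{kd},N\}.
$$

The right-hand side has order $N^{1-t/d}$ if $t<d$, order $\log N$ if $t=d$, and order one if $t>d$.

The lower bounds hold for arbitrary sequences. The first is the classical estimate $e_{n,t}\gtrsim n^{-t/d}$. Among $2n$ disjoint balls of radius $\simeq n^{-1/d}$, at least $n$ contain no node, and one tests with bumps of height $\simeq n^{-t/d}$ on these balls. The second follows from

$$
n\,e_{n,t}+(n+1)\,e_{n+1,t}\ge\sup_{\|f\|_{C^t}\le1}|f(x_{n+1})-\sigma(f)|\gtrsim1 .\qquad∎
$$

By Markov's inequality, the optimal rate holds for all but an arbitrarily small fraction of the indices in $(N,2N]$, with a constant depending on that fraction.

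### 4.3. Greedy sequences in one dimension

Let $\mathbb T=\mathbb R/\mathbb Z$ carry Lebesgue measure $\sigma$, and write $|x|$ for the distance from $x$ to $\mathbb Z$. Consider the Bernoulli kernel $K(x,y)=\frac12(s^2-s+\frac16)$, where $s$ is the fractional part of $x-y$. Then

$$
u_n=\sum_{i\le n}K(\cdot,x_i),\qquad u_n''=-\eta_n .
$$

Here the precision operator is local on mean-zero functions. This allows Lyapunov functions whose resolution varies in space, and these give a much stronger bound.

**Theorem 4.5.** *(i) Suppose that, for some $\kappa\ge0$,*

$$
u_n(y)\ge u_n(x_{n+1})-\kappa|y-x_{n+1}|\qquad\text{for all }y\in\mathbb T,\ n\ge0. \tag{4.6}
$$

*Then $|\eta_N(I)|\le C_\kappa\log^4N$ for all arcs $I$ and all $N\ge2$. Every herding sequence for the Bernoulli kernel satisfies (4.6).*

*(ii) Let $y_1,y_2,\ldots\in[0,1]$ and $F_N(t):=\#\{i\le N:y_i<t\}-Nt$. Suppose that for all $N\ge n_0$ the point $y_{N+1}$ minimizes $\int_0^1F_{N+1}(t)^2\,dt$, given $y_1,\dots,y_N$. Then*

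$$
\sup_{0\le t\le1}\frac{|F_N(t)|}{N}\le C_{n_0}\frac{\log^4N}{N}\qquad\text{for all }N\ge2 .
$$

Part (ii) covers Kritzinger's sequence [12]. By Schmidt's theorem [18], no sequence has star discrepancy $o(N^{-1}\log N)$. The proof of Theorem 4.5 is given in Appendix C.

## 5. Conclusions

For the kernels of Assumption 2.1, a greedy step dissipates quadrature error on every level of a multiresolution analysis. As a consequence, kernel herding converges algebraically faster than Monte Carlo in the associated Sobolev spaces, in every dimension and for every finite smoothness. For $\nu<1$ it is order-optimal on Hölder classes of order $t\ne d$, in the mean over $n$. For the Bernoulli kernel and for Kritzinger's sequence, the discrepancy is optimal up to logarithms at every $n$.

We do not determine the exact rate of $e_n$ in general. In particular, the order $N^{-3/4}$ for the distance kernel on $\mathbb S^2$ remains open. So does the reduction of $\log^4N$ to $\log N$ in Theorem 4.5. Theorems 4.1 and 4.4 do not cover manifolds with boundary, targets whose density vanishes, or infinitely smooth kernels.

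## Appendix A. Pseudodifferential estimates

We use three standard facts, see [22, Chapters II and XII]. All of them are uniform on bounded sets of symbols.

* If $\mathcal B\in OPS^r$ with $r>-d$, its kernel is $O(\operatorname{dist}(x,y)^{-d-r})$ off the diagonal.
* Orders add under composition. The commutator of scalar operators of orders $r$ and $r'$ has order $r+r'-1$.
* If $q$ is a symbol of order $r$ on $\mathbb R$, then $q(\sqrt{-\Delta})\in OPS^r$.

*Proof of Lemma 3.2.* (i) After localization to charts, (W1) gives $|\widehat\varphi(\xi)|\lesssim2^{-jd}(1+2^{-j}|\xi|)^{-R}$. Since $R>m+d$, it follows that $\|\mathcal P\varphi\|_{L^\infty}\lesssim2^{jm}$. This suffices for $\operatorname{dist}(x,y)\le4\cdot2^{-j}$.

For larger distances, the kernel estimate gives $|\mathcal P\varphi(y)|\lesssim2^{-jd}\operatorname{dist}(x,y)^{-d-m}$. The term $\sigma(\varphi)=O(2^{-jd})$ obeys the asserted bound because the diameter is less than one.

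(ii) The symbols $4^i(1-e^{-4^{-i}\tau^2})$ form a bounded set of order $2$. The symbols $2^{-id}e^{-4^{-i}\tau^2}$ form a bounded set of order $-d$. In particular $4^i\mathcal T_i$ is bounded in $OPS^2$, which gives the bound for $\mathcal T_iw$. Moreover,

$$
\mathcal R_i=\mathcal A^{-1}[\mathcal A,\mathcal S_i]=-\mathcal A^{-1}[\mathcal A,I-\mathcal S_i].
$$

Hence $4^i\mathcal R_i$ is bounded in $OPS^1$, and $2^{-id}\mathcal R_i$ is bounded in $OPS^{-d-1}$. The first statement gives $|R_i(x,y)|\lesssim4^{-i}\operatorname{dist}(x,y)^{-d-1}$. The two together bound the local symbols of $\mathcal R_i$ by

$$
C\min\{4^{-i}(1+|\xi|),\ 2^{id}(1+|\xi|)^{-d-1}\}.
$$

Integration in $\xi$ gives $|R_i(x,y)|\lesssim2^{i(d-1)}$. These two kernel bounds prove the claim. ∎

## Appendix B. Multiresolution systems on manifolds

Choose a finite atlas in whose charts $\sigma$ is Lebesgue measure. Such charts arise from arbitrary ones by replacing the first coordinate with a primitive of the density. Let $(\chi_\alpha)$ be a subordinate smooth partition of unity.

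In each chart, take a compactly supported orthogonal tensor-product wavelet basis of $L^2(\mathbb R^d)$, of class $C^R$ and with at least $R$ vanishing moments [14]. Normalize its elements in $L^\infty$. Level zero consists of the scaling functions, and the levels $j\ge1$ consist of the wavelets of successive scales.

In chart $\alpha$, retain the set $\Lambda_\alpha$ of basis functions whose supports meet $\operatorname{supp}\chi_\alpha$. If the coarsest scale is sufficiently fine, all retained supports lie in a compact subset of the chart, and (W1) and (W2) hold. Let $\nabla_j$ collect the retained functions of level $j$ from all charts.

Multiplying the wavelet expansions by $\chi_\alpha$ removes all discarded terms. Thus every $\eta\in H^{-m/2}$ satisfies

$$
\eta=\sum_\alpha\chi_\alpha\sum_{\lambda\in\Lambda_\alpha}\frac{\eta(\psi_\lambda)}{\|\psi_\lambda\|_{L^2}^2}\,\psi_\lambda .
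$$

The wavelet characterization of $H^{-t}(\mathbb R^d)$ [14] shows that both the coefficient map and this reconstruction are bounded. This is (W3). Property (W4) follows by expanding each $\chi_\alpha f$ and using the vanishing moments.

## Appendix C. Proof of Theorem 4.5

Let $\rho\colon\mathbb T\to(0,1]$ be smooth with $|\rho'|\le1/10$. This function plays the role of a local resolution. Put $\mathcal L:=-\partial\rho^2\partial$, and denote by $G=G_\rho$ both $(I+\mathcal L)^{-1}$ and its kernel. The kernel is symmetric and positive, and $\int G(x,y)\,dy=1$. We write $G'$ and $G''$ for its classical derivatives in $y\neq x$. In the sense of distributions,

$$
\partial_y^2G(x,\cdot)=G''(x,\cdot)-\rho(x)^{-2}\delta_x,\qquad\text{so that}\qquad\int G''(x,y)\,dy=\rho(x)^{-2}. \tag{C.1}
$$

**Lemma C.1.** *The function $G(x,\cdot)$ is maximal at $x$, and its superlevel sets are arcs. Moreover,*

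$$
\frac{G(x,y)}{2\rho(y)^2}\le G''(x,y)\le\frac{2G(x,y)}{\rho(y)^2}, \tag{C.2}
$$

$$
G(x,x)+\int|y-x|\,G''(x,y)\,dy+\int\frac{G(x,y)}{\rho(y)}\,dy\lesssim\frac1{\rho(x)}, \tag{C.3}
$$

*with an absolute constant.*

*Proof.* On $(x,x+1)$ we have $(\rho^2G')'=G>0$, and $G$ takes equal values at the endpoints. So $G'$ changes sign exactly once, from negative to positive. This proves the first statement.

The function $p=\rho G'/G$ solves $\rho p'=1-\rho'p-p^2$. Hence $p'<0$ wherever $|p|\ge2$. Since $p$ starts negative and ends positive, $|p|\le2$ throughout. Now (C.2) follows from $\rho^2G''=(1-2\rho'p)G$.

The bound on $p$ also gives $G(x,y)\gtrsim G(x,x)$ for $|y-x|\le\rho(x)/2$. As $G(x,\cdot)$ has integral one, $G(x,x)\lesssim1/\rho(x)$. Testing (C.1) with $|y-x|$ shows that the second term of (C.3) equals $2G(x,x)-2G(x,x+\frac12)$. The third term is at most $(\int G/\rho^2)^{1/2}$, which is $O(1/\rho(x))$ by (C.1) and (C.2). ∎

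Assume (4.6) and fix $N\ge2$. Constants may now depend on $\kappa$, but not on $\rho$. Set

$$
\Lambda:=1+\max_{n\le N}\sup_{I}|\eta_n(I)|,\qquad W_\rho(n):=\langle G_\rho\eta_n,\eta_n\rangle,\qquad M(\rho):=\max_{n\le N}W_\rho(n),
$$

where the supremum runs over all arcs. If $f\ge0$ and its superlevel sets are arcs, the layer cake formula gives

$$
|\eta_n(f)|\le\Lambda\max f,\qquad n\le N. \tag{C.4}
$$

The next proposition is the analogue of (4.3). What matters is that its coefficient $1/4$ is exact.

**Proposition C.2.** *If the sublevel sets of $\rho$ are arcs, then*

$$
M(\rho)\le\frac14M(\rho/2)+\frac{C\Lambda}{\min\rho}\int_{\mathbb T}\frac{dy}{\rho(y)} .
$$

*Proof.* **Step 1: dissipation.** For a given $i$, write $x=x_{i+1}$ and define

$$
v_i(y):=u_i(y)-u_i(x)+\kappa|y-x|\ge0,\qquad V_i:=\int G(x,y)\frac{v_i(y)}{\rho(y)^2}\,dy .
$$

From $u_i''=-\eta_i$ and (C.1) we obtain, for every $y$,

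$$
G\eta_i(y)=-\int\big(u_i(y')-u_i(y)\big)G''(y,y')\,dy'. \tag{C.5}
$$

Since $G1=1$ and $\eta_i(1)=0$, the increment of $W_\rho$ equals $2G\eta_i(x)+G(x,x)-1$. Using (C.5) with $y=x$ and Lemma C.1, we find

$$
W_\rho(i+1)-W_\rho(i)\le-V_i+\frac C{\rho(x_{i+1})}. \tag{C.6}
$$

**Step 2: the error between two resolutions.** Put $G_*:=G_{\rho/2}=4(4I+\mathcal L)^{-1}$ and $z_i:=G_*\eta_i$. For $\tau\ge0$ we have $(1+\tau)^{-1}-(4+\tau)^{-1}\le12(4+\tau)^{-2}$. The spectral theorem therefore gives

$$
W_\rho(i)-\tfrac14W_{\rho/2}(i)\le\|z_i\|_{L^2}^2. \tag{C.7}
$$

The resolvent identity reads $G_*G=\frac43G-\frac13G_*$. All kernels are positive, so $G_*\le4G$ and $G_*G_*\le\frac{16}3G$ hold pointwise for the kernels.

Apply (C.5) to $G_*$, and use $|u_i(y')-u_i(y)|\le v_i(y')+v_i(y)+\kappa|y'-y|$. By (C.1) and Lemma C.1,

$$
|z_i|\lesssim G_*(v_i/\rho^2)+v_i/\rho^2+1/\rho .
$$

Let $h_i(y):=G_*(y,x_{i+1})$. Integrating the last estimate against $h_i$ and using (C.3), we get

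$$
X_i:=\int(|z_i|+h_i)\,h_i\,dy\lesssim V_i+\frac1{\rho(x_{i+1})}. \tag{C.8}
$$

Note that $z_{i+1}=z_i+h_i-1$, where $\int z_i=0$ and $\int h_i=1$. Hence

$$
\|z_{i+1}\|_{L^2}^2-\|z_i\|_{L^2}^2\le2X_i. \tag{C.9}
$$

**Step 3: a time window.** By (C.3) and (C.4), there is an integer $Z\simeq\Lambda/\min\rho$ with $|z_i|\le Z$ for all $i\le N$. Put $T=3Z$. For $n\le N$ and $n'=\max\{0,n-2T\}$, we claim that

$$
\|z_n\|_{L^2}^2\le4\sum_{i=n'}^{n-1}X_i. \tag{C.10}
$$

If $n'=0$, this follows from (C.9). Otherwise let $p=n-T$, fix $y$, and suppress it from the notation. Over each of the intervals $[n',p)$ and $[p,n)$, the numbers $h_i$ sum to at least $T-2Z\ge|z_p|$.

If $z_p>0$, then for $n'\le i<p$,

$$
|z_i|+h_i\ge\Big(z_p-\sum_{i<i'<p}h_{i'}\Big)_+ .
$$

If $z_p<0$, then for $p\le i<n$,

$$
|z_i|\ge\Big(|z_p|-\sum_{p\le i'<i}h_{i'}\Big)_+ .
$$

In either case, comparison with an upper Riemann sum gives

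$$
\sum_{i=n'}^{n-1}(|z_i|+h_i)h_i\ge\int_0^{|z_p|}(|z_p|-s)\,ds=\tfrac12z_p^2 .
$$

Integrating in $y$, and then using (C.9) on $[p,n)$, proves (C.10).

**Step 4: the maximal time.** Choose $n\le N$ with $W_\rho(n)=M(\rho)$. Summing (C.6) over $[n',n)$ gives $\sum V_i\lesssim\sum1/\rho(x_{i+1})$. By (C.8), (C.10) and (C.4),

$$
\|z_n\|_{L^2}^2\lesssim\sum_{i=n'}^{n-1}\frac1{\rho(x_{i+1})}\le2T\int\frac{dy}\rho+\frac{2\Lambda}{\min\rho}\lesssim\frac\Lambda{\min\rho}\int\frac{dy}\rho .
$$

Now apply (C.7). ∎

*Proof of Theorem 4.5(i).* For $y_0\in\mathbb T$ and $\frac1{2N}\le r\le\frac12$, take

$$
\rho(y):=\tfrac1{10}\big(r^2+\pi^{-2}\sin^2\pi(y-y_0)\big)^{1/2}.
$$

Then $\min\rho=r/10$ and $\int dy/\rho\lesssim\log N$. Proposition C.2 applies to every $2^{-k}\rho$ and gives

$$
4^{-k}M(2^{-k}\rho)\le4^{-k-1}M(2^{-k-1}\rho)+C\Lambda r^{-1}\log N .
$$

For $J=\lceil\log_2N\rceil$, inequality (C.6) yields $4^{-J}M(2^{-J}\rho)\lesssim N2^{-J}/r\le1/r$. Summing over $k<J$, we conclude that

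$$
M(\rho)\lesssim\Lambda r^{-1}\log^2N .
$$

Let $f$ be a Lipschitz function supported in $|y-y_0|\le r$, with $|f|\le1$ and $|f'|\le1/r$. The Cauchy–Schwarz inequality gives, for $n\le N$,

$$
\eta_n(f)^2\le W_\rho(n)\int\big(f^2+\rho^2|f'|^2\big)\,dy\lesssim\Lambda\log^2N. \tag{C.11}
$$

Let $\beta_r:=(2r)^{-1}\mathbf 1_{[-r,r]}$. For any arc $I$, the function $\mathbf 1_I*(\beta_{r/2}-\beta_r)$ is a difference of two functions as in (C.11), centered at the endpoints of $I$. The function $\mathbf 1_I*\beta_{1/2}$ is constant. Telescoping over dyadic radii therefore gives

$$
|\eta_n(\mathbf 1_I*\beta_h)|\lesssim\sqrt\Lambda\,\log^2N,\qquad h:=2^{-J}.
$$

If $I^+$ is the $h$-neighborhood of $I$, then $\mathbf 1_I\le\mathbf 1_{I^+}*\beta_h$. It follows that

$$
\eta_n(I)\le\eta_n(\mathbf 1_{I^+}*\beta_h)+2hN\lesssim\sqrt\Lambda\,\log^2N .
$$

Passing to the complementary arc gives the same bound for $-\eta_n(I)$. Hence $\Lambda\lesssim\sqrt\Lambda\log^2N$, that is, $\Lambda\lesssim\log^4N$.

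Finally, $u_n$ is Lipschitz with constant $n/2$. So a herding sequence satisfies (4.6) with $\kappa=\max\{n_0,\|w'\|_{L^\infty}\}$. ∎

*Proof of Theorem 4.5(ii).* Define a sequence on $\mathbb T$ by $x_{2i-1}=y_i/2$ and $x_{2i}=-y_i/2$. Then $u_{2N}$ is even, and $u_{2N}'(s)=-F_N(2s)$ for almost every $s\in(0,\frac12)$. With $y_{N+1}=y$, a direct computation gives

$$
\int_0^1F_{N+1}(t)^2\,dt=4u_{2N}(y/2)+y^2-y+\text{const},
$$

where the constant does not depend on $y$.

Let $N\ge n_0$. The function $y^2-y$ is Lipschitz on $[0,1]$ with constant one. Minimality and evenness therefore show that both points $\pm y_{N+1}/2$ satisfy the inequality in (4.6) for $u_{2N}$, with $\kappa=\frac12$. The difference $u_{2N+1}-u_{2N}$ is Lipschitz with constant $\frac12$. So (4.6) holds with $\kappa=1$ for all $n\ge2n_0$, and with $\kappa=\max\{1,n_0\}$ for all $n$.

Since $2F_N(t)=\eta_{2N}\big((-t/2,t/2)\big)$, the assertion follows from (i). ∎
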